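\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[bookmarks,bookmarksnumbered]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\ot}{\mathbin{\overline{\otimes}}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\rE}{\mathrm{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\mc}{\mathcal}

\begin{document}

\title[II$_1$ factors without non-trivial regular subalgebras]{A class of II$_1$ factors without non-trivial\\ regular subalgebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
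We construct separable II$_1$ factors $M$ in which every regular von Neumann subalgebra is finite dimensional or is the relative commutant of a finite dimensional subalgebra. No amplification of $M$ is a crossed product by a cocycle action of an infinite group. This proves two conjectures of Fern\'andez Quero, Ioana and Tan. More generally, for every countable group $G$ we construct a factor $B\rtimes G$ whose diffuse regular subalgebras all come, up to intertwining, from normal subgroups of $G$. The proofs rest on a classification of the weakly coarse embeddings $M\to M\ot N$, where $N$ is an arbitrary tracial von Neumann algebra.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Background and motivation}
A von Neumann subalgebra $A$ of a II$_1$ factor $M$ is \emph{regular} if the unitaries normalizing $A$ generate $M$. Normal subgroups, Cartan subalgebras, tensor decompositions and cocycle crossed products $M=A\rtimes_{\sigma,c}H$ all give regular subalgebras. Conversely, every irreducible regular subfactor gives a cocycle crossed product decomposition.

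Particular kinds of regular subalgebras have long been known to be absent from certain factors. The free group factors have no diffuse amenable ones \cite{Voi95,OP07} and no tensor decompositions \cite{Ge96}. Ioana, Peterson and Popa \cite{IPP05} found factors with no outer automorphisms, and Vaes \cite{Vae06} found factors with only trivial finite index subfactors. Further indecomposability results hold for non-separable factors such as ultrapowers \cite{Pop83,GKEPT24,Ma26}. For lattices in higher rank simple Lie groups, Alekseev and Brugger \cite{AB19} ask whether every non-trivial regular subfactor of the group factor has finite index.

Recently, Fern\'andez Quero, Ioana and Tan \cite{FIT26} constructed the first separable II$_1$ factors that are not crossed products by actions of infinite groups. They also excluded cocycle actions whose $2$-cocycle is scalar or generates a finite dimensional algebra. Such decompositions give embeddings of $M$ into tensor products of copies of $M$ and $M^{\rm op}$, which they classified. A general cocycle crossed product only gives an embedding $M\to M\ot\rL(H)$, where $H$ could be any countable group. In \cite[Section 1.4]{FIT26} they conjectured the existence of separable II$_1$ factors with each of the following properties:
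\begin{enumerate}
\item every regular subalgebra is finite dimensional or has finite index, in analogy with Margulis' normal subgroup theorem;
\item there is no decomposition as a cocycle crossed product by an infinite group.
\end{enumerate}
We prove both conjectures.

\subsection{Absence of regular subalgebras}
Call a finite dimensional subalgebra \emph{homogeneous} if it is isomorphic to $\C^k\otimes\M_n(\C)$ and its minimal projections have equal trace. In every II$_1$ factor, these subalgebras and their relative commutants are regular. There need not be any others.

\begin{main}\label{A}
There exists a separable II$_1$ factor $M$ such that, for every $t>0$, the regular von Neumann subalgebras of $M^t$ are exactly the homogeneous finite dimensional subalgebras and their relative commutants. In particular, $M^t$ has no proper irreducible regular subfactor.

There are $2^{\aleph_0}$ such factors, none of which embeds into an amplification of another. Moreover, every separable tracial von Neumann algebra embeds into such a factor.
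\end{main}

\begin{main}\label{B}
The factors constructed for Theorem \ref{A} satisfy $M^t\not\cong A\rtimes_{\sigma,c}H$, for every $t>0$ and every trace preserving cocycle action $(\sigma,c)$ of an infinite countable group $H$ on a tracial von Neumann algebra $A$. The same holds for cocycle actions of infinite discrete pmp groupoids on fields of tracial von Neumann algebras.
\end{main}

\subsection{Rigidity for embeddings}
We call an embedding $\theta:M\to M\ot N$ \emph{weakly coarse} if $\rL^2(M\ot N)$, as a $\theta(M)$-$(1\otimes N)$-bimodule, is weakly contained in the coarse bimodule. This holds automatically when $N$ is amenable, and for the comultiplication of any cocycle crossed product. It excludes embeddings such as $x\mapsto 1\otimes x$. Coarse embeddings were studied in \cite{DV24}, and with arbitrary tracial coefficients in \cite{BV22,DrV25}.

\begin{main}\label{C}
There exists a separable II$_1$ factor $M$ such that, for every separable tracial von Neumann algebra $N$, every weakly coarse embedding $M\to M\ot N$ is unitarily conjugate to $x\mapsto x\otimes1$.
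\end{main}

\subsection{Prescribing the regular subalgebras}
Theorem \ref{A} corresponds to the trivial group in the following result. We write $\prec$ for Popa's intertwining relation.

\begin{main}\label{D}
Let $G$ be any countable group. Every outer action of $G$ on a separable II$_1$ factor $D_0$ extends to an outer action on a separable II$_1$ factor $B\supset D_0$ such that $M=B\rtimes G$ has the following property.

For every diffuse regular subalgebra $A\subset M$, there is a normal subgroup $K\lhd G$ with $A\prec_M B\rtimes K$ and $B\rtimes K\prec_M A$. If $A$ is irreducible and $G/K$ has no non-trivial finite normal subgroup, then $A$ is unitarily conjugate to $B\rtimes K$.
\end{main}

Thus, if $G$ is infinite and simple, $B$ is the only proper irreducible regular subfactor of $M$, up to unitary conjugacy.

\begin{remark}
Our factors are not those of \cite{FIT26}, and we do not decide the conjectures for the latter. Nor does Theorem \ref{C} contain their classification of embeddings into tensor powers, which has no coarseness assumption. We do not know whether Theorem \ref{A} holds for some property (T) factor, or with quasi-regular subalgebras in place of regular ones.
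\end{remark}

\subsection{Comments on the proofs}
The comultiplication is due to \cite{PV09}, and the strategy of classifying embeddings to \cite{Ioa10,IPV10,FIT26}. As in \cite{FIT26}, we locate property (T) subfactors using \cite{IPP05}. Since $N$ is arbitrary, we replace the separability argument of \cite{FIT26} by the following mechanism.

Say that $\theta:M\to M\ot N$ \emph{preserves} $X\subset M$ if $\theta(X)\subset X\ot N$. A weakly coarse $\theta$ that preserves $\C p+\C(1-p)$ for a dense set of projections $p$ is trivial. We therefore build $M$ so that each of these two dimensional algebras is the intersection of two rigid subfactors, called \emph{blocks}.

The blocks come in fifteen colours, which $\theta$ must respect, and they are chained together along free group factors, called \emph{links}. If $\theta$ preserves a link, then it preserves the adjacent blocks, and their intersections give further links. A triangle of blocks starts this induction, after one unitary conjugation. Each new block contributes new projections, which are treated at later steps.

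\subsection*{Organization of the paper}
Section \ref{prelim} contains preliminaries. We construct the factors in Section \ref{constr} and classify their embeddings in Section \ref{rigid}. Theorems \ref{A}--\ref{D} are proved in Section \ref{proofs}.

\section{Preliminaries}\label{prelim}

All von Neumann algebras are tracial and separable. Homomorphisms are normal $*$-homomorphisms, and embeddings are unital. We write $X\vee Y$ for the algebra generated by $X$ and $Y$, and $\overline{XY}$ for the closed span in $\rL^2$ of the products $xy$. We refer to \cite{AP17} for background.

\subsection{Intertwining and relative amenability}
Let $S\subset pMp$ and $X\subset M$ be von Neumann subalgebras, and let $\mc G\subset\mc U(S)$ be a subgroup generating $S$. By \cite[Theorem 2.1, Corollary 2.3]{Pop03}, the following are equivalent, and we then write $S\prec X$.
\begin{itemize}
\item There are a homomorphism $\psi:S\to\M_n(X)$ and a nonzero partial isometry $v\in p\M_{1,n}(M)\psi(1)$ with $sv=v\psi(s)$ for all $s\in S$.
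\item No sequence $u_n\in\mc G$ satisfies $\|\rE_X(xu_ny)\|_2\to0$ for all $x,y\in M$.
\item $p\rL^2(M)$ has a nonzero $S$-$X$-subbimodule of finite right dimension.
\end{itemize}
We write $S\prec^sX$ if $Sz\prec X$ for all nonzero projections $z\in S'\cap pMp$. The algebra $S$ is \emph{amenable relative to} $X$ \cite{OP07} if the $S$-$M$-bimodule $p\rL^2(M)$ is weakly contained in $p\rL^2(M)\otimes_X\rL^2(M)$. We use the following facts.
\begin{enumerate}
\item[(I1)] One can arrange that $\rE_{\M_n(X)}(v^*v)$ has support $\psi(1)$. In that case, for $Y\subset X$, the relation $\psi(S)\prec_{\M_n(X)}\M_n(Y)$ implies $S\prec_MY$ \cite[Remark 3.8]{Vae07}.
\item[(I2)] There is a largest projection $z\in S'\cap pMp$ with $Sz\prec^sX$. It commutes with $\mc N_{pMp}(S)$ and is nonzero if $S\prec X$. There is also a largest $z$ such that $Sz$ is amenable relative to $X$, and it too commutes with $\mc N_{pMp}(S)$. If $S\prec^sX$, then $S$ is amenable relative to $X$. If $S\prec X\prec^sY$, then $S\prec Y$ \cite[Lemmas 2.4 and 2.6]{DHI16}.
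\item[(I3)] If $S\nprec X$, then $S_0\nprec X$ for some abelian $S_0\subset S$ \cite[Corollary F.14]{BO08}.
\item[(I4)] If $X_1,X_2$ form a commuting square, $X_1$ is regular in $M$, and $S$ is amenable relative to both, then $S$ is amenable relative to $X_1\cap X_2$ \cite[Proposition 2.7]{PV11}.
\end{enumerate}

\begin{theorem}\label{known}
Let $S\subset pMp$ be a von Neumann subalgebra.
\begin{enumerate}
\item \cite[Theorem 4.3]{IPP05}, \cite[Section 5]{Hou07}. If $M=M_1*_XM_2$ and $S$ is a II$_1$ factor with property (T), then $S\prec M_1$ or $S\prec M_2$.
\item \cite[Theorem A]{Vae13}. Let $M=M_1*_XM_2$ and let $S$ be amenable relative to $M_1$ or $M_2$. Then $S\prec X$, or $\mc N_{pMp}(S)''\prec M_i$ for some $i$, or $\mc N_{pMp}(S)''$ is amenable relative to $X$.
\item \cite[Theorem 1.4]{PV12}. If $M=X\ot\rL(\Lambda)$ with $\Lambda$ hyperbolic and $S$ is abelian, then $S\prec X$ or $\mc N_{pMp}(S)''$ is amenable relative to $X$.
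\item \cite[Theorem 6.2 and its proof]{Pop01}. If $M=X\ot\rL(\Lambda)$ with $\Lambda$ free and $S$ is a II$_1$ factor with property (T), then $S\prec X$.
\end{enumerate}
\end{theorem}

\subsection{Weakly coarse bimodules}
An $X$-$Y$-bimodule is \emph{weakly coarse} if it is weakly contained in $\rL^2(X)\otimes\rL^2(Y)$. The following facts are standard.
\begin{enumerate}
\item[(W1)] Weak coarseness is stable under direct sums, weak containment, conjugation, restriction to subalgebras, and Connes tensor product with an arbitrary bimodule on either side.
\item[(W2)] If $X$ or $Y$ is amenable, every $X$-$Y$-bimodule is weakly coarse. If $S$ is a nonamenable factor, a weakly coarse $S$-bimodule has no nonzero central vector.
\item[(W3)] If $S\subset pMp$ is amenable relative to $X$ and the $S$-$X$-bimodule $p\rL^2(M)$ is weakly coarse, then $S$ is amenable.
\item[(W4)] If $\mc H$ is a weakly coarse $X$-$Y$-bimodule, the $(X\ot N)$-$(Y\ot N)$-bimodule $\mc H\otimes\rL^2(N)$ is weakly contained in $\rL^2(X\ot N)\otimes_N\rL^2(Y\ot N)$.
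\end{enumerate}
For (W4), approximate a vector state of $\mc H$ by convex combinations of vector states of the coarse bimodule. By Hahn--Banach, we may assume that the restrictions to $X$ and to $Y$ converge in norm. After tensoring with a vector state of $\rL^2(N)$, the convergence therefore extends from algebraic to von Neumann tensor products.

An inclusion $X\subset Y$ is \emph{weakly coarse} if the $X$-bimodule $\rL^2(Y)\ominus\rL^2(X)$ is. This property passes to compositions of inclusions and to increasing unions of the larger algebra.

\begin{lemma}\label{amalgam}
Let $Z=W*_XY$, with $X\subset Y$ weakly coarse. Then $W\subset Z$ is weakly coarse. Moreover, $\overline{WY}\cong\rL^2(W)\otimes_X\rL^2(Y)$, and the $W$-$Y$-bimodule $\rL^2(Z)\ominus\overline{WY}$ is weakly coarse.
\end{lemma}

\begin{proof}
Put $W^\circ=\rL^2(W)\ominus\rL^2(X)$ and $Y^\circ=\rL^2(Y)\ominus\rL^2(X)$. Reduced words give
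\begin{align*}
\rL^2(Z)&=\bigoplus_{k\geq0}\rL^2(W)\otimes_X(Y^\circ\otimes_XW^\circ)^{\otimes_Xk}\otimes_X\rL^2(Y),\\
\rL^2(Z)\ominus\rL^2(W)&=\bigoplus_{k\geq0}\rL^2(W)\otimes_X(Y^\circ\otimes_XW^\circ)^{\otimes_Xk}\otimes_XY^\circ\otimes_X\rL^2(W).
\end{align*}
By (W1), every summand that involves $Y^\circ$ is weakly coarse.
\end{proof}

\subsection{Weakly coarse homomorphisms}
Fix a II$_1$ factor $M$ and a tracial von Neumann algebra $N$. \emph{For a subalgebra $X\subset M$, the calligraphic letter $\mc X$ denotes $X\ot N$.} In particular, $\mc M=M\ot N$.

A homomorphism $\alpha:S\to\mc X$ is \emph{weakly coarse} if the $S$-$N$-bimodule $\alpha(1)\rL^2(\mc X)$ is. One may equally use $\alpha(1)\rL^2(\mc M)$, since the $\mc X$-$N$-bimodule $\rL^2(\mc M)$ embeds into a multiple of $\rL^2(\mc X)$. The property passes to subalgebras of $S$. It also passes to $v^*\alpha(\cdot)v$, whenever $v$ is a partial isometry with $vv^*\in\alpha(S)'$.

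\begin{lemma}\label{control}
Let $X,Y\subset M$ and let $\mc H\subset\rL^2(M)$ be a weakly coarse $X$-$Y$-subbimodule. Let $S$ be a nonamenable factor, and let $\alpha:S\to\mc X$ and $\beta:S\to\mc Y$ be homomorphisms, with $\alpha$ weakly coarse. If $\xi\in\alpha(1)\rL^2(\mc M)$ satisfies $\alpha(s)\xi=\xi\beta(s)$ for all $s\in S$, then $\xi\perp\mc H\otimes\rL^2(N)$. In particular:
\begin{enumerate}
\item if $X=Y$ is weakly coarse in $M$, then $\xi\in\rL^2(\mc X)$;
\item if $\rL^2(M)$ is a weakly coarse $X$-$Y$-bimodule, then $\xi=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The projection of $\xi$ onto $\mc H\otimes\rL^2(N)$ is a central vector of the $S$-bimodule $\alpha(1)(\mc H\otimes\rL^2(N))\beta(1)$. By (W4), this bimodule is weakly contained in $\alpha(1)\rL^2(\mc X)\otimes_N\rL^2(\mc Y)\beta(1)$, which is weakly coarse by (W1). Now apply (W2).
\end{proof}

If $X\subset M$ is a subfactor, possibly $\C1$, then $\mc X$ and $\mc M$ have the same center and compatible center valued traces. Comparison of projections in $\mc X$ gives the following \emph{patching principle}. Let $v_k\in\M_{1,n_k}(\mc M)$ be partial isometries with orthogonal left supports and $v_k^*v_k\in\M_{n_k}(\mc X)$. Then there are partial isometries $y_k\in\M_{n_k,1}(\mc X)$ with orthogonal right supports and $y_ky_k^*=v_k^*v_k$. Hence $\sum_kv_ky_k\in\mc M$ is a partial isometry with left support $\sum_kv_kv_k^*$.

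\begin{lemma}\label{conj}
Let $X\subset M$ be a weakly coarse subfactor, $S$ a nonamenable II$_1$ factor and $\theta:S\to p\mc Mp$ a weakly coarse embedding. Let $z$ be the largest projection with $\theta(S)z\prec^s\mc X$. Then there is a partial isometry $v\in\mc M$ such that
\[vv^*=z\qquad\text{and}\qquad v^*\,\mc N_{p\mc Mp}(\theta(S))''\,v\subset\mc X.\]
\end{lemma}

\begin{proof}
Let $z_0\leq z$ be a nonzero projection commuting with $\theta(S)$. Take $\psi:S\to\M_n(\mc X)$ and $v_0$ witnessing $\theta(S)z_0\prec\mc X$, as in (I1). Left multiplication by $v_0$ is an injective bounded $S$-$N$-bimodular map from $\psi(1)(\C^n\otimes\rL^2(\mc X))$ to $p\rL^2(\mc M)$. So $\psi$ is weakly coarse, with $\M_n(N)$ in the role of $N$.

Since $v_0^*v_0$ commutes with $\psi(S)$, Lemma \ref{control}(1) gives $v_0^*v_0\in\M_n(\mc X)$. Thus $v_0^*\theta(S)v_0\subset\M_n(\mc X)$. Maximality and patching now yield $v\in\mc M$ such that $vv^*=z$ and $\alpha=v^*\theta(\cdot)v$ maps $S$ into $\mc X$.

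If $u$ normalizes $\theta(S)$, it commutes with $z$. Then $v^*uv$ intertwines $\alpha$ with its composition by an automorphism of $S$. By Lemma \ref{control}(1), $v^*uv\in\mc X$.
\end{proof}

\section{Construction of the factors}\label{constr}

\subsection{Blocks}
Let $\Gamma$ be a torsion free cocompact lattice in ${\rm Sp}(2,1)$. It is hyperbolic and icc, it has property (T), and its non-trivial elements have cyclic centralizers. Fix an embedding $\F_4<\Gamma$ and put
\[\Lambda_j=\Gamma^j\times\F_4^{\,32-2j},\qquad 1\leq j\leq15.\]
Let $\Sigma<\Lambda_j$ be the diagonal copy of $\F_4$. A \emph{block of colour $j$} is a copy of $\rL(\Lambda_j)$. The counting argument in (2) below is of the kind used in \cite{OP03,DrV25}.

\begin{lemma}\label{blocks}
\begin{enumerate}
\item The inclusion $\rL(\Sigma)\subset\rL(\Lambda_j)$ is weakly coarse.
\item If there is a nonzero weakly coarse homomorphism $\theta:\rL(\Lambda_j)\to\rL(\Lambda_{j'})\ot N$, then $j=j'$.
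\end{enumerate}
\end{lemma}

\begin{proof}
(1) Every double coset other than $\Sigma$ contains an element $g\neq e$ whose last coordinate is trivial. Then $\Sigma\cap g\Sigma g^{-1}$ centralizes $g$, so it is cyclic. The bimodule $\ell^2(\Sigma g\Sigma)$ is a Connes tensor product over $\rL(\Sigma\cap g\Sigma g^{-1})$, hence weakly coarse.

(2) Let $S_1,\dots,S_{32-j}$ be the images under $\theta$ of the tensor factors of $\rL(\Lambda_j)$. For $1\leq k\leq32-j'$, let $T_k\subset\rL(\Lambda_{j'})\ot N$ be obtained by omitting the $k$-th tensor factor.

Let $z\leq\theta(1)$ be a nonzero projection commuting with the image of $\theta$. By (W3), $S_iz$ is not amenable relative to $N$. By (I4), it is not amenable relative to some $T_{k(i)}$. Using (I2), we can shrink $z$, still commuting with the image of $\theta$, so that no nonzero corner $S_iz'$ with $z'\leq z$ is amenable relative to $T_{k(i)}$. We do this successively for all $i$. In particular, $S_iz\nprec T_{k(i)}$.

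By (I3), there is an abelian subalgebra of $S_iz$ that does not intertwine into $T_{k(i)}$. It commutes with $S_lz$ for $l\neq i$. By Theorem \ref{known}(3), $S_lz$ is amenable relative to $T_{k(i)}$, so $k(l)\neq k(i)$. Thus $k$ is injective and $32-j\leq32-j'$. If $S_i$ has property (T), Theorem \ref{known}(4) shows that the $k(i)$-th factor of $\Lambda_{j'}$ is not free. Hence $j\leq j'$ as well.
\end{proof}

\subsection{The inductive construction}\label{induct}
Suppose we are given an algebra $W$ and a finite list of subalgebras $X_1,\dots,X_k\subset W$, each two dimensional or isomorphic to $\rL(\F_2)$. An \emph{elementary step} is the following operation.

First, form $W*Q$, where $Q$ is a new copy of $\rL(\F_2)$, called a \emph{link}. For each $i$, take a block $P_i$ and identify its subalgebra $\rL(\Sigma)$ with $\rL(\F_2)*Q$. Embed $X_i$ into the first free factor, preserving the trace, and surjectively if $X_i\cong\rL(\F_2)$. By Lemmas \ref{amalgam} and \ref{blocks}(1), the inclusion $X_i*Q\subset P_i$ is weakly coarse. The result of the step is
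\[\big(\cdots\big((W*Q)*_{X_1*Q}P_1\big)\cdots\big)*_{X_k*Q}P_k,\]
which does not depend on the order of the list. We say that $P_i$ is \emph{incident} to $Q$, and also to $X_i$ if $X_i$ is a link.

Fix an outer action of a countable group $G$, possibly trivial, on a II$_1$ factor $D_0$. Put $D=D_0\rtimes G$, with canonical unitaries $u_g$. Apply to $D$ the step with empty list, creating a link $Q_0$. Then apply the step with list $(Q_0)$, creating a link $Q_1$ and a block. Call the result $M_1$.

We grow two towers from $M_1$, one for each sign. Put $M_1^\pm=M_1$, $Q_0^\pm=Q_0$ and $Q_1^\pm=Q_1$. Given $M_m^\pm$, let $B_m^\pm$ be generated by $D_0$ and the algebras $u_gPu_g^*$, for $g\in G$ and $P$ a block of $M_m^\pm$. Choose a projection $p_m^\pm\in B_m^\pm\setminus\{0,1\}$ and put
\[C_m^\pm=\C p_m^\pm+\C(1-p_m^\pm).\]
For $n\geq2$, obtain $M_n^\pm$ and a new link $Q_n^\pm$ from $M_{n-1}^\pm$ by the step with list
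\[\big(Q_{n-1}^\pm,\;Q_{n-2}^\pm,\;C_{n-1}^\pm,\;C_{n-2}^\pm\big),\]
omitting the last entry if $n=2$. Let $M^\pm=(\bigcup_nM_n^\pm)''$ and $B^\pm=(\bigcup_nB_n^\pm)''$. By a diagonal enumeration, we make the choices so that
\begin{equation}\label{dense}
\{p_m^\pm\mid m\geq1\}\text{ is $\|\cdot\|_2$-dense in the set of projections of }B^\pm.
\end{equation}

It remains to assign colours. Write $Q_2=Q_2^+$ and $Q_3=Q_3^+$, and let $P_{ij}$ be the block incident to both $Q_i$ and $Q_j$. We require:
\begin{enumerate}
\item[(C1)] each of $P_{01},P_{02},P_{12},P_{23}$ has a colour used by no other block;
\item[(C2)] distinct blocks incident to a common link have distinct colours.
\end{enumerate}
A link is incident to at most six blocks, and a block to at most two links. So each block shares a link with at most ten others, and a greedy choice with $4+11$ colours works. The incidence pattern does not depend on the $p_m^\pm$, and we fix the colouring once and for all. Finally, define
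\[M=M^+*_{M_1}M^-\qquad\text{and}\qquad B=B^+\vee B^-.\]
By associativity of amalgamated free products, $M$ is also the inductive limit obtained from $D$ by performing all the steps, alternating between the two towers. We call the algebras in this sequence \emph{stages}. The first stage is $D$.

\begin{lemma}\label{structure}
\begin{enumerate}
\item Every stage, link and block is weakly coarse in $M$.
\item Let $P$ be attached over $X*Q$ in the step applied to the stage $W$. Then $\rE_P=\rE_X$ on $W$, and the $W$-$P$-bimodule $\rL^2(M)\ominus\overline{WP}$ is weakly coarse. Also, $\rL^2(M)$ is a weakly coarse $W$-$Q$-bimodule.
\item If $P$ is a block and $Y$ is $D$ or a link not incident to $P$, then $\rL^2(M)$ is a weakly coarse $Y$-$P$-bimodule.
\item For $n\geq2$, $Q_n^\pm$ is the intersection of the blocks attached over $Q_{n-1}^\pm*Q_n^\pm$ and $Q_{n-2}^\pm*Q_n^\pm$. For $m\geq1$, $C_m^\pm$ is the intersection of the blocks attached over $C_m^\pm*Q_{m+1}^\pm$ and $C_m^\pm*Q_{m+2}^\pm$.
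\item $B$ is an irreducible nonamenable subfactor of $M$, it is generated by the blocks, and $M=B\rtimes G$. The $B^\pm$ are nonamenable factors.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) and (2). Each amalgamation in the construction is of the type in Lemma \ref{amalgam}. Hence $W$, $W*Q$ and
\[(W*Q)*_{X*Q}P=W*_XP\]
are weakly coarse in $M$. Lemma \ref{amalgam} applied to $W*Q$ shows that $Q$ is weakly coarse in $M$ and that $\rL^2(M)$ is a weakly coarse $W$-$Q$-bimodule.

Since $X$ is a link or finite dimensional, $X\subset W$ is weakly coarse. So is $X\subset P$, as the composition $X\subset X*Q\subset P$. Applying Lemma \ref{amalgam} to $W*_XP$ in both directions gives the remaining assertions.

(3) If $Y$ is created after $P$, use the last assertion of (2). Otherwise $Y\subset W$ and $Y\neq X$, in the notation of (2). Since $\overline{WP}\cong\rL^2(W)\otimes_X\rL^2(P)$, it suffices to show that $\rL^2(W)$ is a weakly coarse $Y$-$X$-bimodule. If $X$ is finite dimensional, use (W2). If $X$ is a link, apply the last assertion of (2) to the later of $X$ and $Y$.

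(4) Two blocks from the same step meet in $(X_1*Q)\cap(X_2*Q)$. This equals $Q$ when $X_1$ and $X_2$ are free. The second assertion follows from $W\cap P=X$ in (2).

(5) By (1) and (W2), $Q_0'\cap M=\C1$. So every subalgebra containing $Q_0$ is a nonamenable irreducible subfactor. Each $p_m^\pm$ lies in a block, so the blocks generate $B$ by \eqref{dense}.

Suppose that $W=B_W\rtimes G$ and $X\subset B_W$. In $W*_XY$, give degree $g$ to $B_Wu_g$ and degree $e$ to $Y$. Since $\rE_X$ vanishes on $B_Wu_g$ for $g\neq e$, rewriting a word in reduced form preserves its total degree. So words of degree $g\neq e$ have trace zero. Thus $W*_XY$ is the crossed product by $G$ of the algebra generated by $B_W$ and the $u_gYu_g^*$. Induction gives $M=B\rtimes G$.
\end{proof}

\section{Rigidity of embeddings}\label{rigid}

Let $M=B\rtimes G$ be as in Section \ref{induct}, and let $N$ be any tracial von Neumann algebra.

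\begin{theorem}\label{embed}
Let $\theta:M\to M\ot N$ be a weakly coarse embedding with $\theta(M)\nprec D\ot N$. Then there are a unitary $w\in M\ot N$ and a group homomorphism $\pi:G\to\mc U(N)$ such that
\[\theta(bu_g)=w\,(bu_g\otimes\pi(g))\,w^*,\qquad b\in B,\ g\in G.\]
\end{theorem}

The main step allows the domain to be a second factor $\widetilde M=\widetilde B\rtimes G$ from the construction. It has the same $D$ and the same colouring, but possibly different two dimensional algebras $\widetilde C_m^\pm$. We use the same letters for corresponding links and blocks of $\widetilde M$ and $M$.

\begin{proposition}\label{pin}
Let $\theta:\widetilde M\to\mc M$ be a weakly coarse embedding with $\theta(\widetilde M)\nprec\mc D$. Then there is a unitary $w\in\mc M$ such that $w^*\theta(\widetilde C_m^\pm)w\subset C_m^\pm\ot N$, for all $m$ and both signs.
\end{proposition}

The proof consists of four claims.

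\begin{claim}\label{locate}
For every block $P$ there are partial isometries $v_{P,V}\in\mc M$, where $V$ ranges over $D$ and the blocks with the colour of $P$, such that
\[\sum_Vv_{P,V}v_{P,V}^*=1,\qquad v_{P,V}v_{P,V}^*\in\theta(P)',\qquad v_{P,V}^*\theta(P)v_{P,V}\subset\mc V.\]
\end{claim}

\begin{proof}
Write $P=S\ot S_1$, where $S=\rL(\Gamma^j)$ has property (T) \cite{CJ85}. Let $z\in\theta(P)'\cap\mc M$ be a nonzero projection. As $W$ runs through the stages, $\rE_{\mc W}$ tends pointwise to the identity. By property (T), the convergence is uniform on the unit ball of $\theta(S)z$. So $\theta(S)z\prec\mc W$ for some stage $W$.

The algebra $\mc W$ is obtained from $\mc D$ by finitely many amalgamations with links and blocks, tensored by $N$, and every link lies in a block. Repeated use of Theorem \ref{known}(1) and (I1) gives $\theta(S)z\prec\mc V$, where $V$ is $D$ or a block.

The algebra $\theta(P)z$ is generated by unitaries normalizing $\theta(S)z$. By Lemma \ref{conj}, there is a nonzero partial isometry $v$ such that $vv^*\leq z$ commutes with $\theta(P)$ and $v^*\theta(P)v\subset\mc V$. If $V$ is a block, it has the colour of $P$ by Lemma \ref{blocks}(2). Maximality and patching finish the proof.
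\end{proof}

\begin{claim}\label{noD}
We have $v_{P,D}=0$ for every block $P$.
\end{claim}

\begin{proof}
Let $P$ and $P_1$ be blocks incident to a common link $Q$. The element $v_{P,D}^*v_{P_1,V}$ intertwines two weakly coarse homomorphisms of $Q$, with values in $\mc D$ and $\mc V$. By Lemmas \ref{control} and \ref{structure}, it vanishes if $V$ is a block, and belongs to $\mc D$ if $V=D$. By symmetry, $v_{P,D}$ and $v_{P_1,D}$ have the same left support.

The incidence graph is connected. So $z=v_{P,D}v_{P,D}^*$ does not depend on $P$, and $v_{P,D}^*v_{P_1,D}\in\mc D$ for all blocks $P,P_1$. Fix $P$ and put $v=v_{P,D}$. Since the blocks generate $\widetilde B$, the projection $z$ commutes with $\theta(\widetilde B)$ and $v^*\theta(\widetilde B)v\subset\mc D$.

If $z\neq0$, then $\theta(\widetilde B)\prec\mc D$. As $\widetilde B$ is regular in $\widetilde M$, Lemma \ref{conj} gives $\theta(\widetilde M)\prec\mc D$, a contradiction.
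\end{proof}

\begin{claim}\label{up}
Let $Q$ be a link and $w\in\mc M$ a unitary with $w^*\theta(Q)w\subset\mc Q$. Then $w^*\theta(P)w\subset\mc P$ for every block $P$ incident to $Q$.
\end{claim}

\begin{proof}
The element $w^*v_{P,V}$ intertwines homomorphisms of $Q$ with values in $\mc Q$ and $\mc V$. If $V\neq P$ is a block with the colour of $P$, then $V$ is not incident to $Q$, by (C2). Lemmas \ref{control}(2) and \ref{structure}(3) then give $v_{P,V}=0$. So $v_{P,P}$ is a unitary. By Lemma \ref{control}(1), $w^*v_{P,P}\in\mc P$, and the claim follows.
\end{proof}

\begin{claim}\label{base}
There is a unitary $w\in\mc M$ with $w^*\theta(Q_0)w\subset\mc Q_0$ and $w^*\theta(Q_1)w\subset\mc Q_1$.
\end{claim}

\begin{proof}
\emph{Step 1: each of $Q_0,Q_1,Q_2$ is preserved up to conjugacy.} For $i=0,1,2$, let $(P_1,P)$ be $(P_{01},P_{02})$, $(P_{01},P_{12})$, $(P_{12},P_{23})$, respectively. In each case, $P$ is attached with $X=Q_i$ to a stage $W$ containing $P_1$, and $Q_i\subset P_1$.

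By (C1) and Claim \ref{noD}, $v_1=v_{P_1,P_1}$ and $v=v_{P,P}$ are unitaries. Define $\alpha=v_1^*\theta(\cdot)v_1:Q_i\to\mc W$ and $\beta=v^*\theta(\cdot)v:Q_i\to\mc P$. The unitary $\xi=v_1^*v$ intertwines $\alpha$ and $\beta$. By Lemmas \ref{control} and \ref{structure}, we have $\xi\in\overline{\mc W\mc P}$ and $\alpha(Q_i)'\cap\mc M\subset\mc W$.

Let $z\in\alpha(Q_i)'\cap\mc M$ be a projection with $\alpha(Q_i)z\nprec\mc Q_i$. Take $s_n\in\mc U(Q_i)$ witnessing this. For $x,x_1\in\mc W$ and $y,y_1\in\mc P$, Lemma \ref{structure}(2) gives
\[\langle\alpha(s_n)z\,xy\,\beta(s_n)^*,x_1y_1\rangle=\tau\big(y_1^*\,\rE_{\mc Q_i}(x_1^*\alpha(s_n)zx)\,y\,\beta(s_n)^*\big)\to0.\]
Hence $\tau(z)=\langle\alpha(s_n)z\xi\beta(s_n)^*,\xi\rangle\to0$, so $z=0$. Thus $\theta(Q_i)\prec^s\mc Q_i$. Lemma \ref{conj} provides unitaries $w_i$ with $w_i^*\theta(Q_i)w_i\subset\mc Q_i$.

\emph{Step 2: the triangle.} For $0\leq i<j\leq2$, both $w_i$ and $w_j$ conjugate $\theta(P_{ij})$ into $\mc P_{ij}$, by Claim \ref{up}. So $a_{ij}=w_i^*w_j\in\mc P_{ij}$ by Lemma \ref{control}(1). Also,
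\[a_{02}=a_{01}a_{12},\qquad a_{01}\in\mc M_1.\]
The block $P_{02}$ meets $(M_1*Q_2)\vee P_{12}$ in $Q_0*Q_2$. Hence $a_{02}\in(Q_0*Q_2)\ot N$. Similarly, $a_{12}\in(Q_1*Q_2)\ot N$.

Consider reduced words in $M_1*Q_2$. In those spanning $\overline{M_1(Q_1*Q_2)}$, every letter that follows a letter from $Q_2$ lies in $Q_1\ominus\C1$, which is orthogonal to $Q_0$. So the projection onto $\rL^2(Q_0*Q_2)$ maps this space into $\overline{Q_0Q_2}$. It follows that
\begin{equation}\label{short}a_{02}\in\overline{\mc Q_0\,(Q_2\otimes1)}.\end{equation}
For $x\in Q_2\otimes1$, put $c_x=\rE_{\mc M_1}(a_{02}x)\in\mc Q_0$ and $d_x=\rE_{\mc M_1}(a_{12}x)\in\mc Q_1$. Then $a_{01}d_x=c_x$. By \eqref{short}, for every nonzero projection $f\in\mc Q_0$ there is $x$ with $fc_x\neq0$.

Take a maximal family of pairs of nonzero partial isometries $c_k\in\mc Q_0$, $d_k\in\mc Q_1$ such that $a_{01}d_k=c_k$ and the $c_kc_k^*$ are orthogonal. Put
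\[f=1-\sum_kc_kc_k^*\in\mc Q_0,\qquad f_1=1-\sum_kd_kd_k^*=a_{01}^*fa_{01}\in\mc Q_1.\]
If $f\neq0$, then $a_{01}(f_1d_x)=fc_x\neq0$ for some $x$, and polar decomposition extends the family. So $f=0$.

Since $c_k^*c_k=d_k^*d_k\in\mc Q_0\cap\mc Q_1=N$, patching with elements $y_k\in N$ gives unitaries $c=\sum_kc_ky_k\in\mc Q_0$ and $d=\sum_kd_ky_k\in\mc Q_1$ with $a_{01}d=c$. Then $w=w_0c=w_1d$ has the required property.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{pin}]
Replace $\theta$ by $w^*\theta(\cdot)w$, with $w$ from Claim \ref{base}. Suppose that $\theta$ preserves $Q_{n-2}^\pm$ and $Q_{n-1}^\pm$. By Claim \ref{up}, it preserves all blocks incident to them. By Lemma \ref{structure}(4), it preserves $Q_n^\pm$. So $\theta$ preserves every link, and hence every block. The second part of Lemma \ref{structure}(4) finishes the proof.
\end{proof}

\begin{lemma}\label{transitive}
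Let $S\subset M$ be a nonamenable subfactor and $\theta:S\to\mc M$ a weakly coarse embedding. Suppose that $\theta(p)\in(\C p+\C(1-p))\ot N$ for a $\|\cdot\|_2$-dense set of projections $p\in S$. Then $\theta(x)=x\otimes1$ for all $x\in S$.
\end{lemma}

\begin{proof}
For $p\neq0,1$ in the dense set, we have $\theta(p)=p\otimes e_p+(1-p)\otimes f_p$ with projections $e_p,f_p\in N$. Here $e_p=\tau(p)^{-1}\rE_N(\theta(p)(p\otimes1))$, and similarly for $f_p$. By continuity, the same formula holds for all projections $p\neq0,1$. Put $a_p=e_p-f_p$, so that
\[\theta(p)=p\otimes a_p+1\otimes f_p.\]
If $p,q$ are nonzero and orthogonal with $p+q\neq1$, then $1,p,q$ are linearly independent. Additivity of $\theta$ gives $a_p=a_{p+q}=a_q$. For arbitrary $p,q\neq0,1$, choose nonzero projections $p_1\leq1-p$, $q_1\leq1-q$ and $r\leq1-(p_1\vee q_1)$ of small trace. Then $a_p=a_{p_1}=a_r=a_{q_1}=a_q$. So $a=a_p$ is independent of $p$.

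We have $(1-\tau(p))\tau(f_p)\leq\tau(p)$. Letting $\tau(p)\to0$ shows that $a$ is a $\|\cdot\|_2$-limit of projections $e_p$, hence a projection. As $e_p=a+f_p$ is a projection, $af_p=0$ for all $p$.

Thus $\xi=1\otimes(1-a)$ commutes with $\theta(S)$, and $\theta(\cdot)\xi$ is a homomorphism into $1\otimes N$. Lemma \ref{control}(2), with $X=M$ and $Y=\C1$, gives $\xi=0$. So $a=1$ and $f_p=0$ for all $p$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{embed}]
Apply Proposition \ref{pin} with $\widetilde M=M$, and conjugate $\theta$ by the resulting unitary. By \eqref{dense} and Lemma \ref{transitive}, $\theta(b)=b\otimes1$ on $B^+$ and on $B^-$, hence on $B$. Then $(u_g^*\otimes1)\theta(u_g)$ lies in $(B\otimes1)'\cap\mc M=1\otimes N$. This defines $\pi(g)$, and $\pi$ is multiplicative because $\theta$ is.
\end{proof}

\section{Proofs of main results}\label{proofs}

\subsection{Regular subalgebras and comultiplications}
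Let $M$ be as in Section \ref{induct} and $t>0$. A regular subalgebra of a II$_1$ factor is either diffuse, or finite dimensional and homogeneous. Indeed, its normalizer fixes the support of its atomic part, and permutes its minimal central projections transitively. The relative commutant of a regular subalgebra is again regular.

\begin{lemma}\label{regular}
Let $A\subset M^t$ be a diffuse regular subalgebra.
\begin{enumerate}
\item $A\nprec(M^\pm)^t$.
\item $A'\cap M^t$ is finite dimensional.
\item If $e\in A'\cap M^t$ is a minimal projection, then $Ae\subset eM^te$ is an irreducible regular subfactor.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $M^t=p\M_k(M)p$. We work in $\M_k(M)=\M_k(M^+)*_{\M_k(M_1)}\M_k(M^-)$.

(1) We adapt the orthogonality argument of \cite{Pop83}. Suppose that $A\prec\M_k(M^+)$; the other sign is symmetric. Take $\psi:A\to\M_l(M^+)$ and a nonzero partial isometry $v\in p\M_{k,l}(M)\psi(1)$ with $av=v\psi(a)$. Put $q=v^*v$. The vectors $\xi=v^*uv$, for $u\in\mc N_{M^t}(A)$, are total in $q\rL^2(\M_l(M))q$ and satisfy
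\begin{equation}\label{normal}\psi(uau^*)\xi=\xi\psi(a),\qquad a\in A.\end{equation}
Let $Y_n=M^+\vee M_n^-$, and let $y_n\in Q_{n+1}^-$ be a unitary of trace zero. Since $y_n$ is free from $Y_n$, the $\M_l(Y_n)$-bimodule $\mc H_n=\M_l(\C)\otimes\overline{Y_ny_nY_n}$ is coarse. Apply \eqref{normal} to unitaries $a$ tending weakly to zero. This shows that $\xi\perp\mc H_n$, and therefore $qy_nq\perp\mc H_n$.

Put $q_n=\rE_{\M_l(Y_n)}(q)$. Then $q_ny_nq_n\in\mc H_n$ and $\|q_ny_nq_n-qy_nq\|_2\to0$, so $\|q_ny_nq_n\|_2\to0$. On the other hand, freeness gives
\[\|q_ny_nq_n\|_2=\|({\rm id}\otimes\tau)(q_n^2)\|_2\geq\tau(q_n^2)\to\tau(q)>0,\]
a contradiction.

(2) Otherwise, $A^c=A'\cap M^t$ is diffuse and regular, so (1) applies to $A$, $A^c$ and $M^t$. By (I3), there is an abelian $A_0\subset A$ with $A_0\nprec\M_k(M_1)$. Its normalizer generates an algebra containing $A^c$. By Theorem \ref{known}(2), $A^c$ is amenable relative to $\M_k(M_1)$.

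Applying Theorem \ref{known}(2) to $A^c$ now shows that $M^t$ is amenable relative to $\M_k(M_1)$. We may assume that $p\in\M_k(Q_2)$. Then $p\M_k(Q_2)p$ is amenable by Lemma \ref{structure}(2) and (W3), a contradiction.

(3) Irreducibility is clear. For regularity we argue as in \cite[Section 8]{FIT26}. Let $u\in\mc N_{M^t}(A)$ satisfy $eue\neq0$. Then $u^*eu$ and $e$ are minimal projections in the same summand of $A^c$, so $ua$ commutes with $e$ for some $a\in\mc U(A^c)$. Thus $eue=(uae)(ea^*e)$ is a scalar multiple of $uae$, which normalizes $Ae$. The elements $eue$ span a dense subspace of $eM^te$.
\end{proof}

Suppose that $M^t=A\rtimes_{\sigma,c}H$, with canonical unitaries $v_h$. The \emph{comultiplication} is the trace preserving embedding
\[\Delta:M^t\to M^t\ot\rL(H),\qquad\Delta(av_h)=av_h\otimes\lambda_h.\]
It exists for every $2$-cocycle $c$. Note that $\Delta(x)=x\otimes1$ if and only if $x\in A$.

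\begin{lemma}\label{comult}
\begin{enumerate}
\item $\Delta$ is weakly coarse and $\Delta(M^t)\nprec D^t\ot\rL(H)$.
\item Let $S\subset M^t$ and let $N\supset\rL(H)$ be tracial. If $\Delta(S)\prec_{M^t\ot N}M^t\otimes1$, then $S\prec A$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The vector $1$ is cyclic for the $\Delta(M^t)$-$\rL(H)$-bimodule $\rL^2(M^t\ot\rL(H))$, and $\tau(\Delta(x)(1\otimes y))=\tau(x)\tau(y)$. So this bimodule is coarse.

By Lemma \ref{regular}(1), $M^t\nprec D^t$. This is witnessed by a sequence $x_n=a_nv_{h_n}$ in the generating group $\{av_h\mid a\in\mc U(A),h\in H\}$. Since $\Delta(x_n)=x_n\otimes\lambda_{h_n}$, the sequence $\Delta(x_n)$ witnesses $\Delta(M^t)\nprec D^t\ot\rL(H)$.

(2) For $x=\sum_hx_hv_h$ and $y,y_1\in N$, we have
\[\|\rE_{M^t\otimes1}((1\otimes y_1)\Delta(x)(1\otimes y))\|_2^2=\sum_h\|x_h\|_2^2\,|\tau(\lambda_hyy_1)|^2,\]
and $\tau(\lambda_hyy_1)\to0$ as $h\to\infty$. So $\Delta$ maps a sequence witnessing $S\nprec A$ to one witnessing $\Delta(S)\nprec M^t\otimes1$.
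\end{proof}

\subsection{Proofs of Theorems \ref{A} and \ref{B}}
Take $G$ trivial and let $D$ be any separable II$_1$ factor. Every separable tracial von Neumann algebra embeds into such a $D$, and hence into $M$.

An embedding $M^t\to M^t\ot N$ amplifies to an embedding $M\to M\ot N$, and this operation respects the hypotheses and the conclusion of Theorem \ref{embed}. So Theorem \ref{embed} holds for $M^t$. With $N=\C$, it shows that every automorphism of $M^t$ is inner. With Lemma \ref{comult}(1), it shows that for every decomposition $M^t=A\rtimes_{\sigma,c}H$ there is a unitary $w\in M^t\ot\rL(H)$ such that
\begin{equation}\label{inner}\Delta(x)=w(x\otimes1)w^*,\qquad x\in M^t.\end{equation}

\begin{proof}[\bf Proof of Theorem \ref{A}]
First let $A\subset M^t$ be an irreducible regular subfactor. Then $M^t=A\rtimes_{\sigma,c}H$, where $H=\mc N_{M^t}(A)/\mc U(A)$. The unitary $w$ in \eqref{inner} commutes with $A\otimes1$, so $w\in1\otimes\rL(H)$. Hence $\Delta(x)=x\otimes1$ for all $x$, that is, $A=M^t$.

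Now let $A\subset M^t$ be any diffuse regular subalgebra. By Lemma \ref{regular}, $A^c=A'\cap M^t$ is finite dimensional, and it is homogeneous because it is regular. Choose minimal projections $e_1,\dots,e_k$, one in each summand of $A^c$. By Lemma \ref{regular}(3) and the previous paragraph, $Ae_i=e_iM^te_i$. The map $a\mapsto ae_i$ is thus supported on a minimal central projection $z_i$ of $A$.

Suppose that $z_i=z_j$ with $i\neq j$. Then $ae_i\mapsto ae_j$ is an isomorphism $e_iM^te_i\to e_jM^te_j$. Since $\tau(e_i)=\tau(e_j)$ and all automorphisms of corners are inner, it is implemented by a partial isometry in $M^t$. This partial isometry lies in $A^c$, which contradicts the choice of $e_i$ and $e_j$.

So the $z_i$ are distinct. Therefore $A$ is all of $(A^c)'\cap M^t\cong\bigoplus_ie_iM^te_i$. This proves the first assertion.

To obtain $2^{\aleph_0}$ factors, let $D=R$ be hyperfinite and fix a dense sequence of non-trivial projections in $Q_0$. For $s\in(0,1/2)$, perform the construction using this sequence as $(p_{2m}^+)_{m\geq1}$ and a projection of trace $s$ in $Q_0$ as $p_1^+$. Use the remaining choices to achieve \eqref{dense}. Call the result $M(s)$.

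Suppose that $M(\tilde s)$ embeds into $M(s)^t$. Since $M(s)^t\ot R\cong M(s)\ot R$, we get an embedding $\theta:M(\tilde s)\to M(s)\ot R$. It is weakly coarse by (W2), and its image does not intertwine into the amenable algebra $D\ot R$. Conjugate $\theta$ as in Proposition \ref{pin}. By Lemma \ref{transitive}, $\theta(x)=x\otimes1$ on $Q_0$. So $\widetilde C_1^+\subset C_1^+$, and $\tilde s=s$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{B}]
If $M^t=A\rtimes_{\sigma,c}H$, then \eqref{inner} and Lemma \ref{comult}(2) give $M^t\prec A$. Hence $H$ is finite.

For a groupoid, we use the reduction from \cite[Section 8]{FIT26}. The functions on the unit space form a regular abelian subalgebra of $M^t$. By Theorem \ref{A}, the unit space is finite. The corner of $M^t$ given by a unit is a cocycle crossed product by its isotropy group, which is therefore finite. So the groupoid is finite.
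\end{proof}

\subsection{Proof of Theorem \ref{C}}
Take $G$ trivial and $D=R$, and let $\theta:M\to M\ot N$ be weakly coarse. By Theorem \ref{embed}, it suffices to show that $\theta(M)\nprec\mc D$. Otherwise, Lemma \ref{conj} gives a nonzero partial isometry $v$ such that $\alpha=v^*\theta(\cdot)v$ is a weakly coarse homomorphism into $\mc D$. As $D$ is amenable, Lemma \ref{control}(2) applies with $X=Y=D$, $\beta=\alpha$ and $\xi=v^*v$. It gives $v=0$, a contradiction. \hfill$\square$

\subsection{Proof of Theorem \ref{D}}
Let $M=B\rtimes G$ be as in Section \ref{induct}. The action on $B$ extends the one on $D_0$, and it is outer by Lemma \ref{structure}(5).

Let $A\subset M$ be diffuse and regular, and take $e$ as in Lemma \ref{regular}(3). Amplifying $Ae\subset eMe$ gives an irreducible regular subfactor $A_0\subset M$ with $A\prec A_0\prec^sA$. By (I2), we may therefore assume that $A$ is irreducible. Write $M=A\rtimes_{\sigma,c}H$. By Lemma \ref{comult}(1) and Theorem \ref{embed},
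\[\Delta=w\Delta_\pi(\cdot)w^*,\qquad\text{where }\Delta_\pi(bu_g)=bu_g\otimes\pi(g).\]

\emph{The normal subgroup.} Let $\delta(\lambda_h)=\lambda_h\otimes\lambda_h$. Since $(\Delta\otimes{\rm id})\Delta=({\rm id}\otimes\delta)\Delta$, there is a unitary conjugating $bu_g\otimes\pi(g)\otimes\pi(g)$ to $bu_g\otimes\delta(\pi(g))$, for all $b$ and $g$. It commutes with $B$, so it lies in $1\otimes\rL(H)\ot\rL(H)$. Taking traces gives $\tau(\pi(g))^2=\tau(\pi(g))$.

Hence $\tau\circ\pi$ is the indicator function of $K=\ker\pi$. Put $B_K=B\rtimes K$. Then $\pi$ gives a trace preserving inclusion $\rL(G/K)\subset\rL(H)$, and $\Delta_\pi$ is the comultiplication of $M$ viewed as a cocycle crossed product of $B_K$ by $G/K$. We have
\[\Delta(B_K)=w(B_K\otimes1)w^*\qquad\text{and}\qquad\Delta_\pi(A)=w^*(A\otimes1)w.\]
Lemma \ref{comult}(2) gives $B_K\prec A$ and $A\prec B_K$.

\emph{Unitary conjugacy.} Assume that $G/K$ has no non-trivial finite normal subgroup. The following argument is in the spirit of \cite[Lemma 8.4]{IPP05}. We index the $u_g$ by representatives of $G/K$.

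The $A$-$B_K$-bimodule $\rL^2(M)$ has a nonzero subbimodule of finite right dimension and one of finite left dimension. The translates of the first by the $v_h$ and the $u_g$ span $\rL^2(M)$, so one of them is not orthogonal to the second. Hence $\rL^2(M)$ contains an irreducible $A$-$B_K$-subbimodule $\mc K$ of finite index. Consider the subgroup
\[F=\{g\in G/K\mid\mc Ku_g\cong\mc K\}.\]
For $g\in F$, Frobenius reciprocity embeds $\rL^2(B_K)u_g$ into $\overline{\mc K}\otimes_A\mc K$. These bimodules are pairwise inequivalent, so $F$ is finite.

Since $B_K$ is irreducible, the spaces $v_h\mc K$ span $\rL^2(M)$. So each $\mc Ku_g$ is isomorphic to some $v_h\mc K$. The stabilizers of their isomorphism classes in $G/K$ are $g^{-1}Fg$ and $F$. Thus $F$ is normal, and hence trivial.

The $\mc Ku_g$ are therefore pairwise orthogonal. They span $\rL^2(M)$, since $A$ is irreducible. So $\rL^2(M)\cong\mc K\otimes_{B_K}\rL^2(M)$ as $A$-$M$-bimodules. In particular, $\mc K$ has right dimension one and is given by an embedding $\varphi:A\to B_K$. The isomorphism provides $u\in\mc U(M)$ with $u^*au=\varphi(a)$, so $A\subset uB_Ku^*$.

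On $uB_Ku^*$, we have $\Delta(x)=w_1(x\otimes1)w_1^*$, where $w_1=\Delta(u)w(u^*\otimes1)$. Taking $x\in A$ shows that $w_1\in1\otimes\rL(H)$. Hence $\Delta(x)=x\otimes1$ on $uB_Ku^*$, and $A=uB_Ku^*$. \hfill$\square$

\end{document}
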